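# Almost all orientably regular maps are chiral

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the proportion of reflexible maps among the orientably regular maps of genus between 2 and $g$ tends to zero faster than any power of $g$. This answers Conder's question whether chirality is more prevalent than reflexibility. The same holds for hypermaps, and almost every hypermap has chirality index $g^{1-o(1)}$. The proof determines the leading constant in the normal subgroup growth of free groups, and of free products of copies of $\mathbb Z$ and $C_2$.

## 1. Introduction

Logarithms are to base 2 unless a base is shown. Put
$$\Delta=C_2*C_2*C_2,\qquad \Lambda=(C_2\times C_2)*C_2 .$$
Their even subgroups are the free group $\Delta^+\cong F_2$ and $\Lambda^+\cong C_2*\mathbb Z$. Orientably regular hypermaps correspond to normal subgroups $N$ of finite index in $\Delta^+$, the index being the number of darts. The hypermap is *reflexible* if $N$ is normal in $\Delta$, and *chiral* otherwise. For maps, replace $\Delta$ by $\Lambda$. Breda d'Azevedo, Jones, Nedela and Škoviera [2] measured chirality by the *chirality index* $|NN^r:N|$, where $N^r$ corresponds to the mirror image.

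Conder [4] singled out, as the most important unanswered question arising from a review of the theory of regular maps, "whether chirality is more prevalent than reflexibility".

**Previous results.** The finite simple groups that carry chiral maps or hypermaps were studied by Leemans and Liebeck [10] and by Lucchini and Spiga [13]. Chen and Tang [3] proved that almost all orientably regular maps and hypermaps with group $S_n$ or $A_n$ are chiral. Conder, Širáň and Tucker [5] showed that infinitely many genera carry no chiral map, so the question should be asked for genus *at most* $g$.

For the total count, only the growth type was known. By Mann [14] and Lubotzky [11], non-abelian free groups have normal subgroup growth of type $x^{\log x}$. Schlage-Puchta and Wolfart [15] (see also [1]) showed that the number of orientably regular hypermaps of genus between 2 and $g$ lies between $g^{c_1\log g}$ and $g^{c_2\log g}$. For $d$-generator groups of order $p^n$, Jaikin-Zapirain [8] obtained the lower bound $p^{(d-1)n^2/4+o(n^2)}$ and the upper bound $p^{(d-1)n^2/2+o(n^2)}$. Reflexible maps also have growth type $g^{\log g}$, so Conder's question depends on the constant in the exponent.

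**New results.** Let $M(g)$ and $H(g)$ be the numbers of orientably regular maps and hypermaps of genus between 2 and $g$, up to isomorphism. Let $M_{\rm ref}(g)$ and $H_{\rm ref}(g)$ count the reflexible ones.

**Theorem A.** *There is $\delta>0$ such that, as $g\to\infty$,*
$$M(g)=g^{(1/4+o(1))\log g},\qquad g^{(1/8-o(1))\log g}\le M_{\rm ref}(g)\le g^{(1/4-\delta)\log g},$$
$$H(g)=g^{(1/2+o(1))\log g},\qquad H_{\rm ref}(g)=g^{(1/4+o(1))\log g}.$$
*The same estimates hold if $g$ bounds the number of darts instead. In particular, almost all orientably regular maps and hypermaps are chiral.*

Write $\mathrm{ns}_\Gamma(n)$ for the number of normal subgroups of index at most $2^n$ in $\Gamma$.

**Theorem B.** *(i) If $\Gamma$ is the free product of $r$ copies of $C_2$ and $d$ copies of $\mathbb Z$, and $\mu=d+r/2-1>0$, then*
$$\log \mathrm{ns}_\Gamma(n)=(\mu/2+o(1))\,n^2 .$$
*(ii) For some $\delta>0$ and all large $n$,*
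$$(1/8-o(1))n^2\le\log\mathrm{ns}_\Lambda(n)\le(1/4-\delta)n^2 .$$

**Theorem C.** *For every $\alpha>0$, almost all hypermaps counted by $H(g)$ have chirality index at least $g^{1-\alpha}$. For some $\alpha_0>0$, almost all maps counted by $M(g)$ have chirality index at least $g^{\alpha_0}$.*

The chirality index is at most $84g$, so the exponent for hypermaps is best possible.

**Corollary D.** *For $d\ge2$ there are $x^{((d-1)/2+o(1))\log x}$ groups of order at most $x$ that can be generated by $d$ elements. There are $g^{(1/2+o(1))\log g}$ quasiplatonic Riemann surfaces of genus between 2 and $g$, of which $g^{(1/4+o(1))\log g}$ are isomorphic to their complex conjugates.*

We do not determine the exact constant for $M_{\rm ref}$, nor do we treat maps of one fixed type.

**Method.** The lower bound starts from a large section of class two, as in [1], and iterates Mann's method of counting subspaces. For the upper bound we build a quotient one chief factor at a time. An involution contributes about $\kappa(n-\kappa)\le n^2/4$ bits, where $\kappa$ measures its conjugacy class. This imitates the count of involutions in a unitriangular group. It gives the constant $1/4$ for both $\Lambda^+$ and $\Lambda$, and Section 6 breaks the tie using the commuting relation in $\Lambda$.

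**Conventions.** For finite modules $U,V$ over $\mathbb F_p$ we write $u,v$ for their dimensions and $\hom(U,V)$ for the dimension of the space of module homomorphisms. The *rank* of a finite group is the largest number of generators needed by a subgroup. If $L\trianglelefteq\Gamma$ has finite index, then $N/(N\cap L)$ has bounded order. Hence:

**(1.1)** On normal subgroups of index at most $2^n$, the map $N\mapsto N\cap L$ has fibres of size $2^{O_L(n)}$.

We use the following published results.

* **(Q1)** The rank of the Schur multiplier of a finite $p$-group is bounded in terms of the rank of the group [12]. Restricting to a Sylow subgroup gives $\dim H^2(G,V)\le c(\operatorname{rank}G)\,v$ for every finite group $G$.
* **(Q2)** A non-abelian finite simple group $T$ satisfies $\dim H^2(T,V)\le17.5\dim V$ for every module $V$ [7], and has at most $|T|^{0.41}$ conjugacy classes [6]. By the classification, $T$ is 2-generated, $|\mathrm{Out}\,T|$ and $|H_2(T)|$ are $|T|^{o(1)}$, and there are at most two simple groups of each order.
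* **(Q3)** A finite subgroup of $GL_k(\overline{\mathbb F}_2)$ with no non-trivial normal 2-subgroup has normal subgroups $H_2\le H_1$ such that the index of $H_1$ is bounded in terms of $k$, $H_2$ is abelian of odd order, and $H_1/H_2$ is a direct product of simple groups of Lie type in characteristic 2 [9].

## 2. The lower bounds

Let $\Gamma$ be as in Theorem B(i), or let $\Gamma=\Lambda$ and $\mu=1/4$. Choose an absolutely simple $\mathbb F_2\Gamma$-module $V$ that is free over each finite free factor. In case (i), map $\Gamma$ onto $SL_2(2)$, injectively on each $C_2$, and take the natural module. For $\Lambda$, map onto $A_5$, injectively on both factors, and take the 4-dimensional deleted permutation module. Counting cocycles on the free factors gives, for every finite $\mathbb F_2\Gamma$-module $U$,
$$\dim\mathrm{Ext}^1(U,V)-\hom(U,V)=\mu uv. \tag{2.1}$$

Fix $t\ge2$. Starting from the kernel of $V$, pass $t$ times to the subgroup generated by squares. The result $\Gamma_t$ acts trivially on every module having a filtration by at most $t$ direct sums of copies of $V$. Put $G=\Gamma/\Gamma_t$. Then $\Gamma_t$ is free of rank $\rho=\mu|G|+1\ge3$. The group $G$ acts faithfully on $\Gamma_t^{\rm ab}$, because $\Gamma_t$ has trivial centralizer and the kernel of $\mathrm{Out}(F_\rho)\to GL_\rho(\mathbb Z)$ is torsion-free (Baumslag–Taylor).

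**A large free module.** Let $q$ be a large prime. Put
$$P_0=[\Gamma_t,\Gamma_t]\Gamma_t^q,\qquad P_1=P_0^2,\qquad P_2=[P_1,P_0]P_1^2,\qquad Q=\Gamma_t/P_0 .$$
By Gaschütz's theorem, $W=P_0/P_1$ is isomorphic to $\mathbb F_2\oplus(\mathbb F_2Q)^{\rho-1}$ as a $Q$-module. Thus $l:=\log|\Gamma:P_1|\sim(\rho-1)q^\rho$. Since $P_0$ is free, commutators embed $\wedge^2W$ in $P_1/P_2$.

Extend scalars to $\overline{\mathbb F}_2$. Each non-trivial character $\chi$ of $Q$ has an eigenspace $W_\chi$ of dimension $\rho-1$. All but a proportion $O_t(1/q)$ of the characters lie in regular $G$-orbits. Choose bases of their eigenspaces whose union is $G$-invariant.

Consider the vectors $w\wedge w'$, for basis vectors $w\in W_\chi$ and $w'\in W_{\chi^{-1}}$. They are independent, fixed by $Q$, and permuted by $G$. For each $w$, at most one $w'$ gives a non-trivial stabilizer. So the number of regular orbits is at least
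$$(1-o(1))\,l\,\frac{\rho-2}{2|G|}\ \ge\ e:=\lfloor\mu l/5\rfloor .$$
The $Q$-fixed part of $P_1/P_2$ is a direct summand, and free $G$-modules are injective. By the Noether–Deuring theorem, $P_1$ therefore maps equivariantly onto $(\mathbb F_2G)^e$. Hence it maps onto the projective cover $M_0$ of the $G$-module $V^e$.

**Many submodules.** We construct $M_0>M_1>\dots>M_t$ with all factors isomorphic to $V^e$, beginning with $M_1=\operatorname{rad}M_0$. Put $H_i=\mathrm{Hom}_G(M_i,V)$. Projectivity of $M_0$, the choice of $\Gamma_t$ and (2.1) give
$$\dim H_i=e+\mu iev^2\qquad(i<t).$$
The restriction $H_{i-1}\to H_i$ has kernel of dimension $e$, so its image has codimension at least $e$. Choose an $e$-dimensional subspace of $H_i$ meeting this image trivially, and let $M_{i+1}$ be its common kernel. There are at least $2^{\mu ie^2v^2}$ choices.

By construction, a homomorphism $M_i\to V$ that kills $M_{i+2}$ also kills $M_{i+1}$. By iteration, $M_{i+1}$ is the common kernel of the homomorphisms $M_i\to V$ that kill $M_t$. So $M_t$ determines the chain.

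We obtain at least $2^{\mu e^2v^2t(t-1)/2}$ normal subgroups of index $2^{l+tev}$. The ratio of the values of $l$ for consecutive primes tends to 1. Therefore
$$\liminf_{n\to\infty}\frac{\log \mathrm{ns}_\Gamma(n)}{n^2}\ge\frac\mu2\Bigl(1-\frac1t\Bigr)\Bigl(1+\frac5{\mu tv}\Bigr)^{-2}.$$
Letting $t\to\infty$ proves both lower bounds in Theorem B.

## 3. Central extensions with operators

Let $F$ be a free group of finite rank. For a simple $\mathbb F_pF$-module $U$, let $k(U)$ be its dimension over its endomorphism field.

**Lemma 1.** *Let $U$ be simple.*

*(a) For every $V$ we have $\hom(U\otimes U,V)\le uv/k(U)$.*

*(b) For each $\varepsilon>0$ there is $J$ such that the following holds when $p=2$ and $k(U)\le1/\varepsilon$. The group $F/C_F(U)$ has at most $J$ composition factors of order 2. If $V$ is simple and $\hom(U\otimes U,V)>\varepsilon uv$, then $F/C_F(V)$ has a normal subgroup of odd order and index at most $J$.*

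*Proof.* (a) The socle of $U^*\otimes V$ contains at most $v$ copies of $U$.

(b) Apply (Q3) to $H=F/C_F(U)$. This gives the first claim. For the second, note that $V$ is a quotient of $U\otimes U$, so it is an $H$-module.

The centralizer of $H_2$ has index at most $k(U)!$, so we may assume that $H_2$ is central in $H_1$. Then $H_1$ is a central product of $H_2$ and quasisimple groups of Lie type, of bounded number and bounded Lie rank. Suppose that one of them, defined over $\mathbb F_{2^f}$, acts non-trivially on $V$. It suffices to bound $f$. Let $Q$ be the product of its $H$-conjugates.

For large $f$, Steinberg's tensor product theorem writes each irreducible $\overline{\mathbb F}_2Q$-module as a tensor product of Frobenius twists of restricted modules. Call the set of twists occurring non-trivially its *support*. This subset of $\mathbb Z/f$ has size at most the logarithm of the dimension, and Galois conjugation translates it. A tensor product of irreducibles with disjoint supports is irreducible.

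Over $\overline{\mathbb F}_2$, write $\overline U=\bigoplus U_i$ and $\overline V=\bigoplus V_j$ as sums of distinct Galois conjugates. The summands have bounded dimension. Fix $i$. For all but a proportion $O_\varepsilon(1/f)$ of the $j$, the $Q$-constituents of $V_j$ have supports disjoint from those of $U_i^*$.

By Clifford's theorem, all $Q$-constituents of $\overline U$ have the same dimension, and those of $V_j$ have dimension at least 2. For these $j$, every $Q$-constituent of $U_i^*\otimes V_j$ is therefore larger than those of $\overline U$, so $\mathrm{Hom}(\overline U,U_i^*\otimes V_j)=0$. For the other $j$, this space has dimension at most $\dim U_i\dim V_j$. Summing gives $\hom(U\otimes U,V)=O_\varepsilon(uv/f)$, which bounds $f$. ∎

Let $M$ be an $F$-module that is a $p$-primary abelian group with $V=M[p]$ finite. Let $U$ be a finite $\mathbb F_pF$-module. Let $X=X(U,M)$ be the group, under Baer sum, of central extensions $1\to M\to E\to U\to1$ with a compatible action of $F$. Let $X_1\le X$ consist of the abelian extensions, and $X_2\le X_1$ of those that split as abstract groups. Commutators and $p$-th powers give
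$$X/X_1\hookrightarrow\mathrm{Hom}_F(U\otimes U,V),\qquad X_1/X_2\hookrightarrow\mathrm{Hom}_F(U,M/pM).$$
Also $X_2=H^1(F,\mathrm{Hom}(U,V))$, a cocycle $\xi$ giving the action $g(m,w)=(gm+\xi_g(w),gw)$ on $M\times U$. For simple $U$ it follows that
$$\log_p|X|\le(\operatorname{rank}F+2)\,uv. \tag{3.1}$$

Suppose that $P\trianglelefteq F$ acts trivially on $M$ and maps equivariantly onto $U$. Call $E$ *inner* if each $g\in P$ acts on $E$ as conjugation by a lift of its image in $U$. The next lemma shows that commutators cost almost nothing for inner extensions. For odd $p$ it is a form of Baer's trick.

**Lemma 2.** *Let $U$ be simple, let $\mathbb F$ be a subfield of $\mathrm{End}_F(U)$, and let $X^\sharp\le X$ be invariant under pullback by $\mathbb F^\times$. The number of inner elements of $X^\sharp$ is at most $|X^\sharp\cap X_1|$ if $p$ is odd, and at most $2^{uv/f}|X^\sharp\cap X_1|$ if $|\mathbb F|=2^f\ge4$.*

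*Proof.* Let $\mathcal B$ be the group of maps $U\times P\to V$ that are homomorphisms in each variable. It is an $\mathbb F$-space through the first variable. With tildes denoting lifts to $E$, define homomorphisms $\alpha,\beta:X^\sharp\to\mathcal B$ by
$$\alpha(E)(w,g)=g(\tilde w)\tilde w^{-1},\qquad \beta(E)(w,g)=\tilde g\tilde w\tilde g^{-1}\tilde w^{-1}.$$
The inner elements form $\ker(\alpha-\beta)$, and $X^\sharp\cap X_1=\ker\beta$. We compare the images of $\alpha-\beta$ and $\beta$.

Pullback $\lambda^*$ by $\lambda\in\mathbb F^\times$ multiplies $\alpha(E)$ by $\lambda$. It scales both variables of $\beta(E)$, viewed as a map on $U\times U$. For odd $p$ we get $(\alpha-\beta)(E+(-1)^*E)=-2\beta(E)$, which suffices.

Let $p=2$. The biadditive maps $U\times U\to V$ form a direct sum of $\mathbb F$-spaces $\mathcal B_i$, $0\le i<f$, where $\mathcal B_i$ is defined by $b(w,\lambda w')=b(\lambda^{2^i}w,w')$. Scaling both variables acts on $\mathcal B_i$ as $\lambda^{1+2^i}$.

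As $|\mathbb F^\times|$ is odd, we can write $X^\sharp=X'\oplus X''$, where every $\mathbb F^\times$-composition factor of $X'$ is the natural module $\mathbb F$, and none of $X''$ is. Now $1+2^i$ is a power of 2 modulo $2^f-1$ only for $i=0$. Therefore
$$\alpha(X'')=0,\qquad\beta(X')\le\mathcal B_0,\qquad\beta(X'')\le\textstyle\bigoplus_{i\ne0}\mathcal B_i .$$

Choose $E_1,\dots,E_m\in X'$ whose images form an $\mathbb F$-basis of $\beta(X')$. Then $mf\le uv$ by Lemma 1(a). Choose an $\mathbb F$-linear projection $\mathrm{pr}:\mathcal B\to\beta(X')$ that kills each $\mathcal B_i$ with $i\neq0$. Setting $0^*E=0$, consider the additive map on $\mathbb F^m$ given by
$$(\lambda_i)\mapsto \mathrm{pr}\,(\alpha-\beta)\Bigl(\sum\lambda_i^*E_i\Bigr)=\sum\bigl(\lambda_i\,\mathrm{pr}\,\alpha(E_i)+\lambda_i^2\beta(E_i)\bigr).$$
Its kernel is defined by $m$ equations $\lambda_i^2=\text{(linear form)}$. They have at most $2^m$ solutions, since square-free monomials span their coordinate ring. The image of $\alpha-\beta$ also contains $\beta(X'')\le\ker\mathrm{pr}$. So it has at least $2^{-m}|\beta(X^\sharp)|$ elements. ∎

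## 4. Extending a chief series

### The setting

Let $R\trianglelefteq F$. A *marking* is a free basis of $F$ consisting of $r$ *marked* elements, whose squares lie in $R$, and $d$ further elements. We assume $\mu=d+r/2-1>0$. Fix finitely many markings with the same $r$ and $d$. Fix also a finite list $\mathcal W$ of $F/R$-modules that are finite 2-groups. For Theorem B(i), one marking and the empty list suffice.

Let $0<\varepsilon<1/2$, and make the following choices in order.

1. Take $J$ from Lemma 1. Choose $L_1\trianglelefteq F$ of finite index that lies in every normal subgroup of index at most $J$ and acts trivially on each member of $\mathcal W$.
2. Choose $K$, at least the order of each member of $\mathcal W$, with $\log K\ge\max(J/\varepsilon,\,|F:L_1|^2/\varepsilon^2)$. A module is *small* if its order is at most $K$, and *large* otherwise.
3. Choose $K'\ge K^{3+\log K}$. Let $L$ be the intersection of $L_1$ with the kernels of all actions of $F$ on groups of order at most $K'$.

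A non-abelian chief factor $U=T^\nu$ of $F$ inside $L$ has order greater than $K'$. By (Q2), we may take $K'$ so large that
$$|H_2(T)|\le|U|^\varepsilon,\qquad\text{and}\qquad|\mathrm{Out}\,U|^r\le|U|^\mu\ \text{ if }\nu<10. \tag{4.1}$$

From now on $n$ is large in terms of these choices. Constants in $O(\cdot)$ depend only on the rank of $F$, while those in $O_\varepsilon(\cdot)$ may depend on all the choices. By (1.1), to bound $\mathrm{ns}_{F/R}(n)$ it suffices to count the subgroups
$$N\trianglelefteq F,\qquad R\cap L\le N\le L,\qquad|L:N|\le2^n .$$
Note that $R$ acts trivially on $L/(R\cap L)$.

**Splittings and lifts.** Let $V$ be an $\mathbb F_p[F/R]$-module and let $a$ be marked. A *splitting* for $a$ is a decomposition $V=V_+\oplus V_-\oplus V_0$ in which $a=\pm1$ on $V_\pm$ and $V_0$ is a free $\mathbb F_pC_2$-module. For odd $p$ we require $V_0=0$. Write $x_a,y_a,2z_a$ for the three dimensions.

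For each small simple $V$, each marking, and each choice of splittings for its marked elements, fix an $F$-module $\widetilde V\cong(\mathbb Q_p/\mathbb Z_p)^v$ with $\widetilde V[p]=V$. We require each splitting to lift to a decomposition of $\widetilde V$ on whose summands $a$ acts as $1$, as $-1$, and by swapping coordinates in pairs. This is possible because $F$ is free. There are finitely many of these lifts.

**Admissible series.** To each $N$ we attach normal subgroups $L\ge A\ge C\ge D\ge N$.

Since $V$ is simple, the fixed module $\widetilde V^N$ is $\widetilde V$ or some $\widetilde V[p^e]$ with $e\ge1$. Let $A_0$ be the subgroup of $L$ acting trivially on all the $\widetilde V^N$. Then $F/A_0$ has rank $O_\varepsilon(1)$, because $GL_v(\mathbb Z_p)$ has finite rank.

Let $A_{i+1}/N$ be the common kernel of the $F$-homomorphisms from $A_i/N$ to the lifts. For every $P\trianglelefteq F$ of finite index acting trivially on $V$, there is an exact sequence
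$$H^1(F,V)\to\mathrm{Hom}_F(P,V)\to H^2(F/P,V). \tag{4.2}$$
With (Q1), this shows inductively that $F/A_i$ has rank $O_\varepsilon(1)$ for $i\le1/\varepsilon$. One of these $i$ has $|A_i:A_{i+1}|\le2^{\varepsilon n}$. Let $A=A_i$ for the first such $i$. Then
$$\operatorname{rank}(F/A)=O_\varepsilon(1),\qquad\log|\mathrm{Hom}_F(A/N,\widetilde V)|\le\varepsilon nv. \tag{4.3}$$

Let $C$ be the subgroup of $A$ centralizing all large 2-chief factors $U$ of $F$ in $A/N$ with $k(U)\le1/\varepsilon$. There are at most $n/\log K$ of these. By Lemma 1, $A/C$ has at most $\varepsilon n$ composition factors of order 2.

Let $C/D$ be the largest $F$-quotient of $C/N$ that is an elementary abelian 2-group and is semisimple as an $L_1$-module.

An *admissible series* for $N$ is an $F$-chief series $L=N_0>N_1>\cdots$ that passes through $A,C,D$ and ends at $N$. Put $U_j=N_j/N_{j+1}$. An abelian factor $U_j$ is *main* if it is a 2-group with $N_j\le C$, or has odd order with $N_j\le A$.

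### The estimate

Fix an admissible series, an index $i$, a marking and a prime $p$. In this subsection we also allow elementary abelian members of $\mathcal W$ to occur as unrefined factors below $C$. Let $I$ be the set of $j<i$ for which $U_j$ is a main $p$-factor.

Fix an $\mathbb F_p[F/R]$-module $V$ with splittings, and a coefficient module $M$ of one of two kinds:

* **(I)** $V$ is small and simple, and $M=\widetilde V^N$. Put $\pi_j=0$.
* **(II)** $V$ is simple or belongs to $\mathcal W$, and $M=V$. Put $\pi_j=\hom(U_j,V)$.

Let $\mathcal H(N_j,M)$ be the group of $F$-homomorphisms $N_j\to M$ that kill $R\cap L$. Write $[g,a]=g^{-1}aga^{-1}$. For $p=2$ and $j\le i$, call $\psi\in\mathcal H(N_j,M)$ *compatible* if, for each marked $a$,
$$\psi([g,a])\text{ has zero }M_+\text{-component whenever }g\in C\text{ and }[g,a]\in N_i .$$
For odd $p$, every $\psi$ is compatible. For $j<i$ with $N_j\le C$, define
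$$\Sigma_j(a)=\{[g,a]N_{j+1}: g\in C,\ [g,a]\in N_j\},$$
$$\Theta_j(a)=\{gN_{j+1}:g\in N_j,\ [g,a]\in N_i\}.$$
Thus $\Theta_j(a)$ is a subgroup of the fixed group $U_j^a$. Since $a$ inverts $[g,a]$ modulo $R\cap L$, we also have $\Sigma_j(a)\subseteq U_j^a$ for 2-factors.

For $j\in I$, let $Z_j$ be the space of cocycles $\xi$ of $F$ in $\mathrm{Hom}(U_j,V)$ that vanish on $R\cap C_F(M)$ and, if $p=2$, satisfy for each marked $a$
$$(\xi_a)_+=0\text{ on }U_j^a,\qquad(\xi_a)_-=0\text{ on }\Sigma_j(a).$$
Omitting the last sum for odd $p$, put
$$\zeta_j=\dim Z_j-u_jv+\sum_a x_a\dim\bigl(U_j^a/\Theta_j(a)\bigr).$$
The space $Z_j$ contains all coboundaries, so $\zeta_j\ge-\hom(U_j,V)$.

**Proposition 3.** *The compatible elements of $\mathcal H(N_i,V)$ form a space of dimension at most*
$$\sum_{j\in I}(\zeta_j+\pi_j)+O(\varepsilon nv).$$

*Proof.* **Step 1: the starting point.** If $N_i$ acts non-trivially on $V$, then $V$ is simple and $\mathcal H(N_i,V)=0$. Every $j\in I$ for which $N_j$ acts non-trivially on $V$ has $\hom(U_j,V)=0$ and hence $\zeta_j\ge0$. We may therefore ignore these $j$ and assume that $N_i$ acts trivially. If $N_i\ge A$, the claim follows from (4.2), (4.3) and (Q1).

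Otherwise let $h\le i$ be the first index with $N_h\le A\cap C_F(V)$. Then $N_h$ acts trivially on $M$. We claim that $\dim\mathcal H(N_h,V)=O_\varepsilon(v)$. If $N_h=A$, as it is in case (I), this follows as before. If not, $U=U_{h-1}$ acts semisimply on $V$ without fixed points.

If $U$ is abelian, it is a $p'$-group and $H^2(F/N_h,V)=0$. If $U=T^\nu$, apply the Künneth formula to each absolutely irreducible constituent of $V|_U$. As $T$ is perfect, only constituents with one or two non-trivial tensor factors contribute in degrees 1 and 2. By (Q2), $H^1(U,V)$ and $H^2(U,V)$ have dimension $O(v)$. By the Hochschild–Serre spectral sequence, so does $H^2(F/N_h,V)$. Now (4.2) proves the claim.

**Step 2: reduction to one factor.** For $h\le j\le i$, let $\mathcal H_j$ be the group of compatible elements of $\mathcal H(N_j,M)$. For $h\le j<i$, an element $\psi\in\mathcal H_{j+1}$ defines an inner extension of $U_j$ by $M$:
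$$E_\psi=(N_j\times M)/\{(g,-\psi(g)):g\in N_{j+1}\}.$$
It splits equivariantly exactly when $\psi$ extends to $N_j$. So the restriction $\mathcal H_j\to\mathcal H_{j+1}$ has kernel $\mathrm{Hom}_F(U_j,M)$, and its cokernel is the group $Y_j$ of classes $E_\psi$.

The ratio $|\mathrm{coker}|/|\ker|$ is multiplicative under composition. The kernel of $\mathcal H_h\to\mathcal H_i$ has order $p^{O(\varepsilon nv)}$, by (4.3) in case (I) and by Step 1 in case (II). Its image has rank $O_\varepsilon(v)$ by Step 1. The space we want is $\mathcal H_i[p]$, and we obtain
$$\dim\mathcal H_i[p]\le\sum_{h\le j<i}\log_p\frac{|Y_j|}{|\mathrm{Hom}_F(U_j,M)|}+O(\varepsilon nv).$$

If $U_j$ is an abelian $p'$-group, then $Y_j=0$. If $U_j=T^\nu$, then $Y_j$ embeds in $\mathrm{Hom}_F(H_2(U_j),M)$. This has order at most $|H_2(T)|^v\le|U_j|^{\varepsilon v}$, because $F$ permutes the simple factors transitively. For $p=2$, the 2-factors in $A/C$ contribute $O(\varepsilon nv)$ by (3.1).

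It remains to treat $j\in I$. Write $U=U_j$. For $p=2$, $E\in X(U,M)$ and $w\in U^a$, put
$$\ell_+(w)=\bigl(a(\tilde w)\tilde w^{-1}\bigr)_+,\qquad\ell_-(w)=\bigl(\tilde w\,a(\tilde w)\bigr)_- .$$
Both are independent of the lift $\tilde w$ and additive in $E$. Moreover, $\ell_+$ is a homomorphism $U^a\to V_+$.

Let $X^\sharp$ consist of the extensions on which $R\cap C_F(M)$ acts trivially and for which, if $p=2$, we have $\ell_+=0$ on $U^a$ and $\ell_-=0$ on $\Sigma_j(a)$ for all marked $a$. Then
$$\log_p|X^\sharp\cap X_2|=\dim Z_j-uv+\hom(U,V).$$
The group $R\cap C_F(M)$ acts trivially on each $E_\psi$. For $p=2$, $E_\psi$ has $\ell_-=0$ on $\Sigma_j(a)$ because $a$ inverts $[g,a]$, and $\ell_+=0$ on $\Theta_j(a)$ by compatibility. So $Y^\sharp=Y_j\cap X^\sharp$ has index at most $2^{\sum_a x_a\dim(U^a/\Theta_j(a))}$ in $Y_j$. For odd $p$ we have $Y^\sharp=Y_j$. It now suffices to prove
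$$|Y^\sharp|\le p^{\pi_j+\varepsilon uv}\,|X^\sharp\cap X_2|. \tag{4.4}$$

**Step 3: $U$ is small.** Let $E=E_\psi$. The subgroup $N_j$ induces all inner automorphisms of $E$.

In case (II), suppose that $E$ is non-abelian. Then $V$ belongs to $\mathcal W$ or is a quotient of $U\otimes U$, so $|E|\le K'$. Hence $L$ acts trivially on $E$, a contradiction. Thus $Y_j\le X_1$, which gives (4.4).

In case (I), push $E$ out to an extension $\widetilde E$ by $\widetilde V$. The set $E_0=\{e\in\widetilde E:e^p\in V\}$ is an invariant subgroup of order $p^{u+2v}\le K'$ that maps onto $U$. So $L$ acts trivially on $E_0$, and $\widetilde E^N=E_0M$. Since $N$ acts trivially on $E$, and both $E$ and $\widetilde E^N$ are extensions of $U$ by $M$, we get $E=E_0M$.

It follows that $A$ acts trivially on $E$, so $E$ is abelian. The divisible group $\widetilde V$ then has a complement in $\widetilde E$, and this complement lies in $E_0\le E$. Thus $Y_j\le X_2$, which gives (4.4).

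**Step 4: $U$ is large.** Now $U$ is simple, and $|X_1:X_2|\le p^{\pi_j}$ in both cases. So we need
$$|Y^\sharp|\le p^{\varepsilon uv}|X^\sharp\cap X_1|.$$
This follows from Lemma 2 if $p$ is odd, and is immediate if $\hom(U\otimes U,V)\le\varepsilon uv$.

Otherwise $p=2$ and, by Lemma 1 and the choice of $L_1$, we have $k(U)\le1/\varepsilon$ and $L_1$ acts on $V$ through a group of odd order. By the theorems of Clifford and Maschke, $\mathrm{Hom}(U,V)$ is a semisimple $L_1$-module. Also $C$ acts trivially on $U$ and on $M$; for large $V$, use that $V$ is a quotient of $U\otimes U$.

The action of $C$ on $E_\psi$ is therefore given by an $F$-homomorphism $C/N\to\mathrm{Hom}(U,V)$, which must kill $D$. If $N_j\le D$, then $E_\psi$ is abelian and we are done.

Suppose finally that $U$ is a factor of $C/D$. Let $\mathcal Z$ be the $F$-fixed part of the centre of the image of $\mathbb F_2L_1$ in $\mathrm{End}(C/D)$. That image is a semisimple algebra. The ring $\mathcal Z$ preserves all submodules and commutes with $F$. So it acts on $U$ through a field $\mathbb F\le\mathrm{End}_F(U)$ that preserves
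$$\Sigma_j(a)=U\cap(a-1)(C/N_{j+1}).$$
Hence $X^\sharp$ is $\mathbb F^\times$-invariant.

A simple $L_1$-constituent of $U$ has dimension at least $u/|F:L_1|$, and its absolutely irreducible constituents have dimension at most $1/\varepsilon$. So its endomorphism field has degree at least $\varepsilon u/|F:L_1|$. The field $\mathbb F$ is isomorphic to the subfield fixed by the stabilizer of this constituent in $F/L_1$. Its degree is therefore at least $\varepsilon u/|F:L_1|^2\ge1/\varepsilon$. Lemma 2 completes the proof. ∎

## 5. Counting series: proof of Theorem B(i)

For a main 2-factor $U_j$, let $S_j(a)$ be the span of $\Sigma_j(a)$, and put $s_j(a)=\dim S_j(a)$ and $t_j(a)=\dim\Theta_j(a)$. For a main factor of odd order, let $s_j(a)$ and $t_j(a)$ be the dimensions of the $-1$ and $+1$ eigenspaces of $a$. Let $n^*$ be the sum of $\log|U_j|$ over the non-abelian factors.

**Lemma 4.** *For $p=2$ there are numbers $e_a\ge0$, with $\sum_ae_a\le\mu n^*$, such that*
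$$\sum_{j\in I}(u_j-t_j(a))\le\sum_{j\in I}s_j(a)+e_a .$$

*Proof.* Consider the indices $j<i$ with $N_j\le C$. Put $c_j=\log|C_{C/N_j}(a)|$. Let $\iota_j(a)$ be the index of the image of $C_{C/N_{j+1}}(a)$ in $C_{C/N_j}(a)$. Orbit counting gives
$$c_{j+1}-c_j=\log|U_j|-\log|\Sigma_j(a)|=\log|U_j^a|-\log\iota_j(a). \tag{5.1}$$
We also have $\sum_j(c_{j+1}-c_j)=\sum_j\log|\Theta_j(a)|$. Use the first expression in (5.1) for 2-factors and the second for the other factors, where $\Theta_j(a)\le U_j^a$. This gives the stated inequality with $e_a=\sum\log\iota_j(a)$, summed over the factors that are not 2-groups.

The usual connecting map gives $\iota_j(a)\le|H^1(C_2,U_j)|$. This equals 1 when $U_j$ has odd order. Let $U_j=T^\nu$. We show that $\prod_a\iota_j(a)\le|U_j|^\mu$.

If $g$ centralizes $U_j$ and $[g,a]\in N_j$, then $[g,a]\in N_{j+1}$. So $\iota_j(a)\le|\mathrm{Out}\,U_j|$, and (4.1) settles the case $\nu<10$.

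Let $\nu\ge10$, and suppose that $a$ normalizes $f_a$ of the simple factors. Swapped pairs contribute nothing to $H^1$. A normalized factor contributes at most its number of $a$-twisted conjugacy classes. This is the number of $a$-invariant classes, so $\iota_j(a)\le|T|^{0.41f_a}$ by (Q2).

We have $\sum_af_a\le2\mu\nu+2$. For $d\ge1$ this holds because $r\le2\mu$. For $d=0$ it holds because transitivity gives $\sum_a(\nu-f_a)/2\ge\nu-1$. Finally, $0.41(2\mu\nu+2)\le\mu\nu$ since $\mu\nu\ge5$. ∎

The *shape* of an admissible series records the positions of $A,C,D$, the orders of the factors, and the numbers $s_j(a)$ for all marked elements. There are $2^{O(n\log n)}$ shapes. Fix a shape and a marking. For a prime $p$ and an index $i$, put
$$m=\sum_{j\in I}u_j,\qquad\kappa_a=\sum_{j\in I}s_j(a),$$
$$\Phi_p(i)=\frac{d-1}2m^2+\sum_a\kappa_a(m-\kappa_a)=\frac\mu2m^2-\sum_a\Bigl(\kappa_a-\frac m2\Bigr)^2 .$$
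We bound the number of choices for $N_{i+1}$, given $N_0,\dots,N_i$.

**Factors that are not main.** If $U_i=T^\nu$, then $N_{i+1}$ is determined by a homomorphism $F\to\mathrm{Aut}\,U_i$. This gives $|U_i|^{O(\log n)}$ choices.

If $U_i=V$ is abelian, it is a simple module for $F/N_i$. The number of its possible isomorphism types is at most $\min(|F:N_i|,p^{O(v^2)})\le|V|^{O(\sqrt n)}$. If $V$ is not main, then $I$ is empty. Proposition 3, with $V_+=0$ when $p=2$, gives $|V|^{O(\varepsilon n)}$ choices.

**Main factors.** Let $V=U_i$ be main, and put $s_a=s_i(a)$. If $p=2$, first choose the subspaces $S_i(a)$, which lie between $(a-1)V$ and $V^a$. For each choice fix a splitting with $S_i(a)=V_-\oplus(a-1)V$. There are at most $4\cdot2^{x_ay_a}$ choices for $S_i(a)$, and the surjection $N_i\to V$ is compatible. For every $p$ we have $s_a=y_a+z_a$ and $v-s_a=x_a+z_a$.

Apply Proposition 3, using (I) for small $V$ and (II) for large $V$. In the latter case $\sum\pi_j\le nv/\log K\le\varepsilon nv$.

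A cocycle in $Z_j$ is determined by its values on the marking, and it vanishes on each $a^2$. Since $\mathrm{Hom}(U_j,V_0)$ is a free $C_2$-module, the $V_0$-component of $\xi_a$ lies in a space of dimension $z_au_j$. The other two components satisfy the vanishing conditions defining $Z_j$ if $p=2$. For odd $p$, they vanish on the $+1$ and $-1$ eigenspaces respectively. Hence
$$\zeta_j\le(d-1)u_jv+\sum_a\bigl[x_a(u_j-t_j(a))+y_a(u_j-s_j(a))+z_au_j\bigr].$$
By Lemma 4, $\sum_{j\in I}\zeta_j\le B+\mu n^*v$, with the last term absent for odd $p$, where
$$B=(d-1)mv+\sum_a\bigl[(v-s_a)\kappa_a+s_a(m-\kappa_a)\bigr].$$
Direct expansion gives
$$\Phi_p(i+1)-\Phi_p(i)=B+\frac{d-1}2v^2+\sum_as_a(v-s_a).$$
For odd $p$, call the last two terms the *surplus*. For $p=2$, subtract the cost $\sum x_ay_a$ of choosing the $S_i(a)$, which leaves the surplus
$$\frac{d-1}2v^2+\sum_az_a(v-z_a). \tag{5.2}$$

The surplus is at least $-1/2$. This is clear if $d\ge1$ or $v=1$. Otherwise the marked elements have no common eigenvector. Then $\sum z_a\ge v$ for $p=2$, and $\sum\min(s_a,v-s_a)\ge v$ for odd $p$, so the surplus is non-negative.

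Thus $\log_p$ of the number of choices for $N_{i+1}$ is at most
$$\Phi_p(i+1)-\Phi_p(i)+\mu n^*v+O(\varepsilon nv), \tag{5.3}$$
again without the term $\mu n^*v$ for odd $p$.

**Summation.** Now let $m$ and $\kappa_a$ denote the final values for $p=2$. We have $n^*\le n-m$. The odd primes together contribute at most $\mu(n-m)^2/(2\log3)\le\mu(n-m)^2/3$ bits. Adding the bounds gives the following result.

**Proposition 5.** *The logarithm of the number of admissible series of a given shape is at most*
$$\frac\mu2n^2-\frac\mu6(n-m)^2-\sum_a\Bigl(\kappa_a-\frac m2\Bigr)^2+O(\varepsilon n^2).$$

Summing over shapes and letting $\varepsilon\to0$ completes the proof of Theorem B(i). ∎

## 6. Reflexible maps: proof of Theorem B(ii)

Let $F$ be free on $a,b,c$, and let $R$ be the normal closure of $a^2,b^2,c^2,(ab)^2$. Then $F/R=\Lambda=\Omega*\langle c\rangle$, where $\Omega=\{1,a,b,ab\}$. We use the markings $(a,b,c)$, $(a,ab,c)$ and $(b,ab,c)$. Each has $r=3$, $d=0$ and $\mu=1/2$, so Proposition 5 gives the constant $1/4$. We must improve on it.

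### Useful factors

Given $\eta>0$, let $L_\eta$ be the intersection of the kernels of all $\mathbb F_2F$-modules of dimension less than $1/\eta$. Call a finite abelian 2-group $W$ with $F$-action *narrow* if its rank is at most $\eta\log|W|$. Call it *wide* if it is elementary abelian, has simple socle, and has dimension at least $1/\eta$. Call it *useful* if it is narrow or wide. The *size* of a finite group means the logarithm of its order.

Let $P$ be a finite quotient of two normal subgroups of $F$ contained in $L_\eta$, and suppose that $R$ acts trivially on $P$. Let $Z_\eta(P)$ be the subgroup of elements of order at most 2 fixed by $L_\eta$.

**Lemma 6.** *There are a constant $\tau\geq 1$ and a finite list of useful modules, both depending only on $\eta$, with the following property. Every such $P$ has an $F$-invariant series whose factors are chief factors or members of the list, and each of whose terms $P_0$ satisfies*
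$$\log|P_0|\le\tau\bigl(w(P_0)+\log|Z_\eta(P)|+1\bigr).$$
*Here $w(P_0)$ is the total size of those factors within $P_0$ that are useful or are not 2-groups.*

*Proof.* Let $L_\eta$ have $e$ generators. An element of $P$ is determined modulo $Z_\eta(P)$ by its square and its commutators with these generators. So for invariant $Q\le P$,
$$|Z_\eta(P/Q)|\le|Z_\eta(P)|\,|Q|^{e+1}. \tag{6.1}$$
Define $Z^0=1$ and $Z^{k+1}/Z^k=Z_\eta(P/Z^k)$. Fix $t$ with $t/(1+\log t)\ge\eta^{-2}$. We build the series from the bottom, repeatedly making one of two moves and passing to the quotient.

*Move 1: $Z^t\ne Z^{t-1}$.* Let $Q$ be the $F$-closure of an element of $Z^t\setminus Z^{t-1}$. The series $Q_0=Q$, $Q_{k+1}=[Q_k,L_\eta]Q_k^2$ has exactly $t$ non-trivial factors. Call this number the *height*. The first factor has dimension at most $|F:L_\eta|$, and each later factor has at most $e+1$ times the dimension of the previous one. So $|Q|$ is bounded.

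The derived length of $Q$ is at most $1+\log t$. Hence some factor of its derived series has height at least $\eta^{-2}$. This factor is a subdirect product of modules with simple socle, so one of these, $W$, has size at least $\eta^{-2}$. Either $W$ is narrow or $W[2]$ is wide. Choose a series of $Q$ with this useful section as one factor and all other factors chief. Then factor out $Q$.

*Move 2: $Z^t=Z^{t-1}$.* Refine $Z^t$ into chief factors and factor it out. The quotient has trivial $Z_\eta$. If the quotient is non-trivial, factor out a minimal invariant subgroup as well. This subgroup is wide or is not a 2-group.

Apart from the groups $Z^t$ in Move 2, the size removed in each move is at most a constant times its contribution to $w$. By (6.1), the size of each such $Z^t$ is at most a constant times the size removed since the previous one, with $\log|Z_\eta(P)|$ added for the first. Summing proves the lemma. ∎

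We choose constants in the following order.

1. Put $\eta_1=1/20$, with constant $\tau_1$ from Lemma 6. Choose a small absolute constant $\gamma_1>0$, and put $\theta=\gamma_1/(80\tau_1)$.
2. Choose $\eta_2,\gamma_2>0$ small in terms of $\theta$, and let $\tau_2$ be the constant for $\eta_2$.
3. Choose $\sigma>0$ small in terms of all these.
4. Let $\mathcal W$ be the union of the two lists, and finally choose $\varepsilon$ small. We take $K'$ large enough that $L\le L_{\eta_1}\cap L_{\eta_2}$.

### Typical subgroups

**Lemma 7.** *There is $\delta_1>0$, independent of the small number $\varepsilon$, such that all but $2^{(1/4-\delta_1)n^2}$ of the subgroups $N$ have the following properties.*

1. *Every admissible series has final values $m\ge(1-\sigma)n$ and $|\kappa_x-n/2|\le\sigma n$ for $x=a,b,ab,c$.*
2. *Every chief factor in $L/N$ has size at most $\sigma n$.*
3. *Every $F$-invariant elementary abelian 2-section of $C/D$ or $D/N$ that is centralized by $L_{\eta_1}$ or $L_{\eta_2}$ has size at most $\sigma n$.*

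*Proof.* Property 1 follows from Proposition 5, applied to the three markings.

Given property 1, a factor $V$ violating property 2 is a main 2-factor, and $v>1$. Rename the involutions of $\Omega$ so that $z_a\ge z_b\ge z_{ab}$. We have $V^\Omega\cap V^c=0$, $\dim V^c\ge v/2$ and $\dim V^\Omega\ge v/4$. So $z_a+z_b\ge v/2$ and $z_c\ge v/4$. Also $z_a\le z_b+z_{ab}\le2z_b$.

Thus $z_a,z_b,z_c$ lie in $[v/6,v/2]$ and have sum at least $v$. On this interval $z(v-z)\ge zv/3+v^2/12$. So the surplus (5.2) is at least $v^2/12$. Record the position of $V$ and this marking in the shape, and retain the surplus in (5.3). This saves at least $\sigma^2n^2/12$.

A section violating property 3 is a module for a fixed finite group. So it contains $V^k$ with $V$ simple and $k\ge c_0n$, where $c_0>0$ is independent of $\varepsilon$. Then $N$ has at least $2^{k(k-1)/2}$ admissible series. By Proposition 5, there are only $2^{n^2/4+O(\varepsilon n^2)}$ admissible series in all. ∎

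Call $N$ *typical* if it has these three properties. For typical $N$, apply Lemma 6 upwards from $N$, first in $D/N$ and then, if $D$ is reached, in $C/D$. Use $\eta_2$ until the size covered first reaches $\gamma_2n$, and call this part *zone 2*. Then start again in the quotient, using $\eta_1$ until a further $\gamma_1n$ is covered, and call this part *zone 1*.

By Lemma 7, both zones lie in $C/N$, and each overshoots by at most $\sigma n$. By Lemmas 6 and 7,
$$\text{the useful factors in zone }k\text{ have total size at least }\gamma_kn/(2\tau_k). \tag{6.2}$$
Refine and complete this to an admissible series. Add the positions and kinds of the useful factors, and the positions of the zones, to its shape. There are still $2^{o(n^2)}$ shapes.

At every position in zone $k$, the running totals satisfy
$$m=n+O(\gamma_kn),\qquad\kappa_x=n/2+O(\gamma_kn)\quad(x=a,b,ab,c). \tag{6.3}$$
So the increments of $\Phi_2$ in (5.3) allot to a useful factor $W$ in zone $k$ at least
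$$\bigl(\tfrac12-O(\gamma_k)\bigr)\,n\log|W| \tag{6.4}$$
bits. We count the series of each shape as before, but cross certain useful factors in a single step. If such a factor starts at $N_i$, this costs at most $\log|\mathcal H(N_i,W)|+o(n)\log|W|$ bits, including the choice of the isomorphism type of $W$.

### Narrow factors

Let $W$ be narrow and in the list. Apply the restriction sequences of Step 2 of Proposition 3 with coefficients $W$ and no compatibility condition, starting at $L$. By (3.1) and (4.1),
$$\log|\mathcal H(N_i,W)|\le5n\operatorname{rank}W+O_\varepsilon(1)\le\tfrac14n\log|W|+O_\varepsilon(1).$$
Compared with (6.4), each narrow factor saves at least $\frac1{10}n\log|W|$ bits.

If narrow factors make up at least half of the useful size in zone 1, we save $\gamma_1n^2/(40\tau_1)$ bits, which is enough. We may therefore assume that the wide factors of zone 1 have total dimension at least $\gamma_1n/(4\tau_1)=20\theta n$.

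### Wide factors

A wide module $U$ has $\dim U^F\le1$ and $\dim U^c\ge u/2$. Hence
$$\dim U^\Omega\le u/2+1. \tag{6.5}$$

Every $\mathbb F_2\Omega$-module $U$ has a filtration whose factors are trivial one-dimensional modules or permutation modules $\mathbb F_2[\Omega/\langle x\rangle]$ with $x\neq1$, in which the number $q(U)$ of the latter satisfies
$$q(U)\ge\tfrac18\bigl(\operatorname{rank}(a-1)+\operatorname{rank}(b-1)\bigr)\ge\tfrac18\operatorname{codim}U^\Omega .$$
Indeed, a non-fixed vector generates a submodule of dimension at most 4 that has such a permutation module as a quotient. Factoring out this submodule lowers each of the two ranks by at most 4, and induction applies. By (6.5), $q(U)\ge u/20$ for each wide factor of zone 1. So $\sum q(U)\ge\theta n$ over these factors.

Now let $V$ be a wide factor in zone 2, starting at $N_i$. Rename the involutions of $\Omega$ so that $z=z_b$ is the least of $z_a,z_b,z_{ab}$ on $V$. Apply Proposition 3, case (II), with the marking $(a,b,c)$ and with $V_+=0$ in each splitting. Every homomorphism is then compatible.

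In this application, leave the wide factors of zone 1 unrefined. This does not affect (6.3). Indeed, $C$ centralizes every small factor, so $\Sigma_j(x)$ is a subspace for such a factor, and its dimension is additive under refinement by (5.1).

Since $V$ has simple socle, $\pi_j\le u_j\le\eta_2u_jv$. For $\xi\in Z_j$ and $x=a,c$, the value $\xi_x$ lies in a space of dimension $y_x(u_j-s_j(x))+z_xu_j$. By (6.3), each of these two dimensions sums over $j$ to $nv/2+O(\gamma_2nv)$. Together they cancel $-\sum u_jv$, up to $O(\gamma_2nv)$.

It remains to count the $\xi\in Z_j$ with $\xi_a=\xi_c=0$. As $\xi$ vanishes on $R$, the relations $ab=ba$ and $b^2=1$ show that $\xi_b$ is an $\Omega$-homomorphism. It maps the $\Omega$-submodule $S_j(b)$ into $V^b\cap V_0=(b-1)V$. Let $h_j$ be the dimension of the space of such homomorphisms. By (6.5) we have two bounds:
$$h_j\le(u_j-s_j(b))(v/2+1)+s_j(b)\,z,$$
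$$h_j\le(u_j-2q(U_j))(v/2+1)+q(U_j)(v-z)\le u_j(v/2+1)-q(U_j)\,z .$$
The first comes from restricting to $S_j(b)$. The second comes from the filtration of $U_j$, since $\mathrm{Hom}_\Omega(\mathbb F_2[\Omega/\langle x\rangle],V)=V^x$ has dimension at most $v-z$.

If $z\le v/4$, the first bound and (6.3) give $\sum h_j\le(3/8+\eta_2+O(\gamma_2))nv$. If $z>v/4$, the second gives $\sum h_j\le(1/2+\eta_2-\theta/4)nv$. In either case
$$\dim\mathcal H(N_i,V)\le\bigl(\tfrac12-\tfrac\theta4+2\eta_2+O(\gamma_2+\varepsilon)\bigr)nv .$$

Compared with (6.4), every useful factor $W$ of zone 2, narrow or wide, now saves at least $\frac\theta8n\log|W|$ bits. By (6.2), the total saving is at least $\theta\gamma_2n^2/(16\tau_2)$.

In all cases the saving is a positive multiple of $n^2$ that does not depend on $\varepsilon$. Taking $\varepsilon$ small enough proves Theorem B(ii). ∎

## 7. The remaining deductions

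**Proof of Theorem A.** Theorem B gives the estimates by number of darts. For reflexible objects, apply (1.1) to the even subgroup.

By the Riemann–Hurwitz formula, a hypermap with $x$ darts has genus at most $1+x/2$, and an orientably regular one of genus $g\ge2$ has at most $84(g-1)$ darts. Only polynomially many orientably regular hypermaps with at most $x$ darts have genus 0 or 1. They come from spherical triangle groups and from sublattices of the translation subgroups of Euclidean triangle groups. Constant factors in the bound on the number of darts affect only the $o(1)$ terms. The estimates by genus follow, after decreasing $\delta$. ∎

**Proof of Theorem C.** Apply Proposition 3 with $F=F_2$, $R=1$ and $r=0$, at the end of an admissible series for $N\cap L$. Restriction from $N$ to $N\cap L$ has kernel of dimension $O_\varepsilon(v)$. So for every $N\trianglelefteq F_2$ of index at most $2^n$ and every simple module $V$,
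$$\log|\mathrm{Hom}_F(N,V)|\le(\log|F:N|+o(n))\log|V| .$$
Count chief series as in Section 5. It follows that, for $l\le l'\le n$, a normal subgroup of index $2^l$ contains at most
$$2^{(l'^2-l^2)/2+o(n^2)} \tag{7.1}$$
normal subgroups of $F_2$ of index $2^{l'}$.

Take $n=\log(84g)$, and apply (7.1) to $NN^r$, which corresponds to a reflexible hypermap. By Theorem B, the number of hypermaps with $|\Delta^+:NN^r|\ge2^{\alpha n}$ is at most
$$2^{n^2/2-\alpha^2n^2/4+o(n^2)}=o(H(g)).$$
The number with fewer than $2^{(1-\alpha)n}$ darts is also $o(H(g))$. So almost all have chirality index at least $2^{(1-2\alpha)n}$, where $\alpha>0$ is arbitrary.

By (7.1) and Theorem B(ii), at most $2^{(1/4-\delta+\alpha_0+o(1))n^2}$ maps have chirality index at most $2^{\alpha_0n}$. This is $o(M(g))$ for $\alpha_0=\delta/2$. ∎

**Proof of Corollary D.** A group of order at most $x$ has at most $x^d$ generating $d$-tuples, so the first claim follows from Theorem B(i).

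The quasiplatonic surfaces are those that carry orientably regular hypermaps. Each one of genus between 2 and $g$ carries at most $(84g)^2$ such hypermaps. Theorem A therefore gives their number, and also the lower bound for the self-conjugate ones.

For the upper bound, let $S$ be a quasiplatonic surface with an anticonformal automorphism. This induces an anticonformal involution of the sphere $S/\mathrm{Aut}\,S$, which either fixes the three branch points or swaps two of them. Accordingly, the lift of the full automorphism group to the hyperbolic plane is generated by three reflections, or by a reflection and a rotation. So $S$ is determined by a normal subgroup of index at most $168g$ in $C_2*C_2*C_2$ or in $C_2*\mathbb Z$. Both groups have $\mu=1/2$, and Theorem B(i) applies. ∎
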